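\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}^{\mathfrak m}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}

\title{Period polynomials, strongly free relations\\ and the depth of multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cusp forms for $\operatorname{SL}_2(\mathbb Z)$ give quadratic relations in the depth-graded motivic Lie algebra. These relations are expected to be strongly free, which would imply the upper bound predicted by Broadhurst and Kreimer. We divide them into four families according to their weight modulo $12$ and prove that any three of the families together are strongly free. We deduce an unconditional bound for multiple zeta values in every weight and depth, which has the Broadhurst--Kreimer form and accounts for five sixths of the cusp forms. The case of all four families is not settled here.
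\end{abstract}

\tableofcontents

\section{Introduction}

Let $D_r\Z_n$ be the $\Q$-vector space spanned by the multiple zeta values of weight $n$ and depth at most $r$. Its dimension is expected to be governed by the spaces $S_k$ of cusp forms for $\operatorname{SL}_2(\mathbb Z)$. Set
\[
\mathsf E(x)=\frac{x^2}{1-x^2},\qquad
\mathsf O(x)=\frac{x^3}{1-x^2},\qquad
\mathsf S(x)=\sum_k\dim S_k\,x^k=\frac{x^{12}}{(1-x^4)(1-x^6)}.
\]

\begin{Conjecture}[Broadhurst--Kreimer \cite{BK}]\label{conj:BK}
We have
\[
\sum_{n,r\ge0}\dim\big(D_r\Z_n/D_{r-1}\Z_n\big)x^ny^r
=\frac{1+\mathsf E(x)y}{1-\mathsf O(x)y+\mathsf S(x)y^2-\mathsf S(x)y^4}.
\]
\end{Conjecture}

The lower bounds in this conjecture are transcendence statements. The upper bounds for $\dim D_r\Z_n$ would follow from a property of one explicit quadratic algebra.

Let $V$ be the vector space with basis $\sigma_3,\sigma_5,\ldots$, where $\sigma_m$ has weight $m$ and depth $1$. The even period polynomials of weight $k$ define a subspace $R_k\subset V\otimes V$ of dimension $\dim S_k$, see Definition~\ref{def:R}. These are the relations of Ihara and Takao \cite{Ih}, see also \cite{GKZ,Sch}. For a set $K$ of even weights, put
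\[
R_K=\bigoplus_{k\in K}R_k,\qquad A_K=T(V)/(R_K),\qquad
\mathsf S_K(x)=\sum_{k\in K}\dim S_k\,x^k.
\]
The space $R_K$ is called \emph{strongly free} if the sequence
\begin{equation}\label{eq:resolution}
0\longrightarrow A_K\otimes R_K\longrightarrow A_K\otimes V\longrightarrow A_K\longrightarrow\Q\longrightarrow0
\end{equation}
is exact. This means that the relations have no dependencies in any depth.

\begin{Conjecture}\label{conj:free}
The space $\bigoplus_kR_k$ is strongly free.
\end{Conjecture}

Conjecture~\ref{conj:free} is part of the conjectural description of the depth-graded motivic Lie algebra in \cite{Br21}. It is studied as a Koszul property by Enriquez and Lochak \cite{EL}, and a closely related distributivity conjecture is due to Carr, Gangl and Schneps \cite{CGS}. The published evidence known to us concerns small depth or small weight. Goncharov \cite{Go} treats depths $2$ and $3$ by means of the cohomology of $\operatorname{GL}_2(\mathbb Z)$ and $\operatorname{GL}_3(\mathbb Z)$, and Tasaka \cite{Ta} studies totally odd multiple zeta values in depth $4$.

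We do not prove either conjecture in full. Our results hold in all depths and all total weights, but they restrict the weights of the cusp forms that are used. Divide the even weights $k\ge4$ into the four families
\begin{equation}\label{eq:families}
k\equiv0\bmod4,\qquad k\equiv2\bmod12,\qquad k\equiv6\bmod12,\qquad k\equiv10\bmod12.
\end{equation}

\begin{Theorem}\label{thm:free}
Let $K$ be a set of even weights which misses at least one of the families \eqref{eq:families}. Then $R_K$ is strongly free. In particular, $A_K$ is Koszul of global dimension at most $2$, and its Hilbert series with respect to weight and depth is
\[
\frac1{1-\mathsf O(x)y+\mathsf S_K(x)y^2}.
\]
\end{Theorem}

The second family in \eqref{eq:families} contributes $x^{26}/(1-x^{12})^2$ to
\[
\mathsf S(x)=\frac{x^{12}+x^{16}+x^{18}+x^{20}+x^{22}+x^{26}}{(1-x^{12})^2}.
\]
Leaving it out gives the following bound.

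\begin{Theorem}\label{thm:bound}
Let $\mathsf S'(x)=\mathsf S(x)-x^{26}/(1-x^{12})^2$, and define the numbers $b_{n,r}$ by
\[
\sum_{n,r\ge0}b_{n,r}x^ny^r
=\frac{1+\mathsf E(x)y}{1-\mathsf O(x)y+\mathsf S'(x)y^2-\mathsf S'(x)y^4}.
\]
Then, for all $n,r\ge0$,
\[
\dim D_r\Z_n\le b_{n,0}+b_{n,1}+\cdots+b_{n,r}.
\]
The same bound holds for motivic multiple zeta values. One may also replace $\mathsf S'$ by $\mathsf S_K$ for any $K$ as in Theorem~\ref{thm:free}.
\end{Theorem}

In Section~\ref{sec:periods} we show that an element of $R_k$ is determined by any $\dim S_k$ of its coefficients, provided they are independent with respect to antisymmetry. In Section~\ref{sec:free} we combine this with an inductive criterion for strong freeness. The criterion is a variant of the arguments of Anick \cite{An} and Labute \cite{La}, and it also covers amalgamated products of free algebras. Section~\ref{sec:depth} contains the application to multiple zeta values. It uses the filtration of the free algebra by period polynomials, an idea taken from \cite{CGS}.

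\section{Period polynomials}\label{sec:periods}

\subsection{The quadratic relations}

We abbreviate $s_j=\sigma_{2j+1}$ for $j\ge1$, and we write an even weight as $k=2N+2$.

\begin{Definition}\label{def:R}
The space $R_k\subset V\otimes V$ consists of the tensors $\sum_{j=1}^{N-1}c_j\,s_{N-j}\otimes s_j$ with $c_j\in\Q$ for which the polynomial
\[
P(X,Y)=\sum_{j=1}^{N-1}c_jX^{2N-2j}Y^{2j}
\]
satisfies
\[
P(X,Y)+P(Y,X)=0,\qquad P(X,Y)+P(Y,X+Y)+P(X+Y,X)=0.
\]
\end{Definition}

The first equation says that $c_{N-j}=-c_j$. Hence $R_k$ consists of Lie elements of $T(V)$.

\begin{Example}
The space $R_{12}$ is spanned by $[\sigma_3,\sigma_9]-3[\sigma_5,\sigma_7]$. Up to sign, this corresponds to $P=X^2Y^2(X^2-Y^2)^3$.
\end{Example}

Let $S_k(\R)$ be the space of cusp forms of weight $k$ with real Fourier coefficients. For $f\in S_k(\R)$, the function $t\mapsto f(it)$ is real valued, and we set
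\[
r_m(f)=\int_0^\infty f(it)\,t^m\,dt.
\]
By the Eichler--Shimura theorem \cite[\S1.1]{KZ}, the even period polynomials of cusp forms form a copy of $S_k$ complementary to the line spanned by $X^{k-2}-Y^{k-2}$ in the space of all even period polynomials. Removing the two extreme coefficients gives the following form of this result.

\begin{Theorem}\label{thm:ES}
The formula
\[
c_j=(-1)^j\binom{2N}{2j}r_{2j}(f),\qquad 1\le j\le N-1,
\]
defines an isomorphism $S_k(\R)\to R_k\otimes\R$.
\end{Theorem}

\subsection{Sign changes and coefficients}

We use the classical fact that a function orthogonal to a Chebyshev system has many sign changes, cf.\ \cite{KS}. All the details are included.

\begin{Lemma}\label{lem:zeros}
Let $d=\dim S_k$ and $0\ne f\in S_k(\R)$. Then $f(it)$ has at most $d-1$ zeros with $t>1$.
\end{Lemma}

\begin{proof}
We have $k=12d+4a+6b$ with $a\in\{0,1,2\}$ and $b\in\{0,1\}$. The forms
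\[
\Delta^dE_4^aE_6^bJ^m,\qquad 0\le m\le d-1,
\]
are a basis of $S_k(\R)$, where $J=E_4^3/\Delta$. So $f=\Delta^dE_4^aE_6^b\,p(J)$ for a nonzero polynomial $p$ of degree at most $d-1$. The points $it$ with $t>1$ are non-elliptic and pairwise inequivalent under $\operatorname{SL}_2(\mathbb Z)$. Hence $\Delta$, $E_4$ and $E_6$ do not vanish at these points, and $J$ takes distinct values at them.
\end{proof}

\begin{Lemma}\label{lem:cheb}
Let $\lambda_0,\ldots,\lambda_m$ be distinct positive numbers and let $\epsilon\in\{\pm1\}$. A nontrivial real linear combination of the functions $t^{\lambda_i}+\epsilon t^{-\lambda_i}$ has at most $m$ zeros with $t>1$, counted with multiplicity.
\end{Lemma}

\begin{proof}
In the variable $u=\log t$, the combination is an exponential sum with at most $2m+2$ distinct real exponents. By Rolle's theorem and induction on the number of terms, it has at most $2m+1$ real zeros, counted with multiplicity. It is an even or an odd function of $u$, so at most $m$ of these zeros are positive.
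\end{proof}

\begin{Proposition}\label{prop:coefficients}
Let $k=2N+2$. Let $I\subset\{1,\ldots,N-1\}$ satisfy $|I|\ge\dim S_k$ and $j+j'\ne N$ for all $j,j'\in I$, including $j=j'$. Then the map
\[
R_k\longrightarrow\Q^I,\qquad \sum_jc_j\,s_{N-j}\otimes s_j\longmapsto(c_j)_{j\in I},
\]
is injective.
\end{Proposition}

\begin{proof}
Suppose it is not. By Theorem~\ref{thm:ES} there is a nonzero $f\in S_k(\R)$ with $r_{2j}(f)=0$ for all $j\in I$. Put $\epsilon=(-1)^{k/2}$. From $f(i/t)=\epsilon t^kf(it)$ we get
\[
r_{2j}(f)=\int_1^\infty f(it)\,t^N\big(t^{2j-N}+\epsilon t^{N-2j}\big)\,dt.
\]
The numbers $\lambda_j=|2j-N|$, $j\in I$, are positive and distinct by the assumption on $I$. Up to sign, the bracket in the integral is $t^{\lambda_j}+\epsilon t^{-\lambda_j}$. Therefore
\begin{equation}\label{eq:orth}
\int_1^\infty f(it)\,t^Nh(t)\,dt=0
\end{equation}
for every linear combination $h$ of these functions.

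Let $t_1,\ldots,t_m$ be the points of $(1,\infty)$ at which $f(it)$ changes sign. By Lemma~\ref{lem:zeros} we have $m+1\le|I|$. Choose $m+1$ of the functions, and choose a nontrivial combination $h$ of them which vanishes at $t_1,\ldots,t_m$. By Lemma~\ref{lem:cheb}, these zeros are simple and $h$ has no other zeros in $(1,\infty)$. So $f(it)h(t)$ does not change sign on $(1,\infty)$ and has only finitely many zeros there. This contradicts \eqref{eq:orth}.
\end{proof}

\section{Strongly free relations}\label{sec:free}

\subsection{An inductive criterion}

For a set $B$ of positive integers, let $V_B\subset V$ be the span of the $s_j$ with $j\in B$, and let $\pi_B:V\to V_B$ be the coordinate projection.

\begin{Definition}
Let $R\subset V\otimes V$ be a weight-graded subspace. A nonempty collection $\mathcal B$ of sets of positive integers is \emph{adapted} to $R$ if for every $B\in\mathcal B$ there are a set $C$ disjoint from $B$ and a set $B'\in\mathcal B$ such that
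\begin{enumerate}
\item[(i)] the map $\id\otimes\pi_C$ is injective on $R$,
\item[(ii)] we have $(\id\otimes\pi_C)(R)\subset V_{B'}\otimes V_C$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:criterion}
If there is a collection adapted to $R$, then $R$ is strongly free.
\end{Proposition}

\begin{proof}
Let $A=T(V)/(R)$, let $A_r$ be its component of depth $r$, and put $A_{-1}=0$. Denote by $\mu_r:A_r\otimes V\to A_{r+1}$ the multiplication. Since $A$ is quadratic, for every $r\ge0$ we have an exact sequence
\begin{equation}\label{eq:rightexact}
A_{r-1}\otimes R\xrightarrow{\ \partial_r\ }A_r\otimes V\xrightarrow{\ \mu_r\ }A_{r+1}\longrightarrow0,
\end{equation}
where $\partial_r$ is the restriction of $\mu_{r-1}\otimes\id$. We have to show that every $\partial_r$ is injective. We prove this by induction on $r$, together with the statement
\[
(\mathrm P_r)\qquad \mu_r\text{ is injective on }A_r\otimes V_B\text{ for every }B\in\mathcal B.
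\]
Both assertions are clear for $r=0$.

Let $r\ge1$ and assume $(\mathrm P_{r-1})$. Take $B\in\mathcal B$, with $C$ and $B'$ as in the definition. By (ii), the map $(\id\otimes\pi_C)\circ\partial_r$ equals the composition
\[
A_{r-1}\otimes R\xrightarrow{\ \id\otimes\id\otimes\pi_C\ }
A_{r-1}\otimes V_{B'}\otimes V_C\xrightarrow{\ \mu_{r-1}\otimes\id\ }A_r\otimes V_C.
\]
The first arrow is injective by (i), and the second one by $(\mathrm P_{r-1})$. In particular, $\partial_r$ is injective.

Now let $\xi\in A_r\otimes V_B$ satisfy $\mu_r(\xi)=0$. By \eqref{eq:rightexact} we can write $\xi=\partial_r\eta$. As $B$ and $C$ are disjoint, we have $(\id\otimes\pi_C)\partial_r\eta=0$. Hence $\eta=0$ and $\xi=0$. This proves $(\mathrm P_r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}

In each case we give a collection adapted to $R_K$. Conditions (i) and (ii) can be checked separately for each weight $k=2N+2\in K$. We use the bound
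\begin{equation}\label{eq:dim}
\dim S_k\le\Big\lfloor\frac{k}{12}\Big\rfloor=\Big\lfloor\frac{N+1}6\Big\rfloor.
\end{equation}

\medskip\noindent\textbf{Case 1.} Suppose that $K$ contains no weight $k\equiv4\alpha+2\bmod12$, where $\alpha\in\{1,2,3\}$. This covers the last three families in \eqref{eq:families}. For all weights in $K$ we then have $N\not\equiv2\alpha\bmod6$. Put
\[
C=\{j\ge1\mid j\equiv\alpha\bmod6\},\qquad B=B'=\{j\ge1\mid j\notin C\},\qquad\mathcal B=\{B\},
\]
and let $I=C\cap\{1,\ldots,N-1\}$.

No two elements of $C$, equal or not, add up to $N$. So $N-j\in B$ for every $j\in I$, which is (ii). Moreover,
\[
|I|=\Big\lfloor\frac{N+5-\alpha}6\Big\rfloor\ge\Big\lfloor\frac{N+1}6\Big\rfloor.
\]
Hence (i) follows from \eqref{eq:dim} and Proposition~\ref{prop:coefficients}.

\medskip\noindent\textbf{Case 2.} Suppose that $K$ contains no weight divisible by $4$. Then $N$ is even for all weights in $K$. Let $\mathcal B$ consist of the set of even and the set of odd positive integers. For $B\in\mathcal B$, let $C=B'$ be the other member of $\mathcal B$.

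Since $j$ and $N-j$ have the same parity, (ii) holds. For (i), put
\[
I=\{j\in C\mid j<N/2\}.
\]
No two elements of $I$ add up to $N$, and $|I|\ge\lfloor(N-2)/4\rfloor$. For $N\ge8$ we have $(N-2)/4\ge(N+1)/6$, so Proposition~\ref{prop:coefficients} applies by \eqref{eq:dim}. For $N=2,4,6$ we have $k=6,10,14$, and $R_k=0$.

\medskip
In both cases Proposition~\ref{prop:criterion} shows that \eqref{eq:resolution} is exact. It is a linear free resolution of $\Q$ of length at most $2$. So $A_K$ is Koszul of global dimension at most $2$, and taking Euler characteristics gives the Hilbert series. \qed

\begin{Remark}
In Case 2 every relation is the sum of a tensor in $\sigma_3,\sigma_7,\sigma_{11},\ldots$ and a tensor in $\sigma_5,\sigma_9,\sigma_{13},\ldots$, and each of the two summands determines the relation. Thus $A_K$ is the amalgamated product
\[
\Q\langle\sigma_3,\sigma_7,\ldots\rangle\ *_{T(R_K)}\ \Q\langle\sigma_5,\sigma_9,\ldots\rangle.
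\]
\end{Remark}

\section{The depth filtration}\label{sec:depth}

\subsection{Motivic multiple zeta values}

Let $\HH=\bigoplus_n\HH_n$ be the algebra of motivic multiple zeta values, with its increasing depth filtration $D_r\HH$. We have $D_0\HH=\HH_0=\Q$ and $D_r\HH=0$ for $r<0$. The period map sends $D_r\HH_n$ onto $D_r\Z_n$. Let $\g$ be the motivic Lie algebra, with its decreasing depth filtration $D^r\g$. We need the following known results.

\begin{Theorem}\label{thm:motivic}
\begin{enumerate}
\item[(i)] The Lie algebra $\g$ is free on generators $\sigma_{2j+1}$, $j\ge1$, whose images in $\Q\langle e_0,e_1\rangle$ equal $\operatorname{ad}(e_0)^{2j}e_1$ up to terms of depth at least $2$. So its enveloping algebra is $\U=T(V)$.
\item[(ii)] There is an isomorphism of weight-graded $\U$-modules $\HH\cong\U^\vee\otimes\Q[f_2]$. Here $\U^\vee$ is the graded dual of $\U$, the element $f_2$ has weight $2$, and $\U$ acts on the first factor.
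\item[(iii)] An element of $D^a\g$ maps $D_r\HH$ into $D_{r-a}\HH$.
\item[(iv)] For every $k$, we have $R_k\subset D^4\g$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For (i) and (ii) see \cite{DG} and \cite{Br12}. Part (iii) is the compatibility of the motivic coaction with the depth filtration, see \cite[\S4]{Br21}. The inclusion $R_k\subset D^3\g$ is the period polynomial relation, see \cite{Sch} and \cite{Br21}. By the parity theorem \cite{Br21}, the quotient $D^3\g/D^4\g$ vanishes in even weight. This gives (iv).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bound}}

Fix a set $K$ as in Theorem~\ref{thm:free}.

\begin{Definition}
Let $F^r\U$ be the span of all products, in any order, of $a$ elements of $V$ and $b$ elements of $R_K$, where $a+4b\ge r$.
\end{Definition}

This is a decreasing algebra filtration with $F^0\U=\U$. Define the numbers $u_{n,r}$ by
\[
\sum_{n,r\ge0}u_{n,r}x^ny^r=\frac1{1-\mathsf O(x)y+\mathsf S_K(x)y^2-\mathsf S_K(x)y^4}.
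\]

\begin{Lemma}\label{lem:filtration}
For all $n,r\ge0$, we have $\dim(\U/F^r\U)_n\le\sum_{i<r}u_{n,i}$.
\end{Lemma}

\begin{proof}
The algebra $\gr_F\U$ is generated by the classes of $V$ in degree $1$ and the classes of $R_K$ in degree $4$. The image of $R_K\subset V\otimes V$ in $\gr_F^2\U$ is zero. So there is a surjection of bigraded algebras from the free product
\[
A_K*T(R_K)\longrightarrow\gr_F\U,
\]
where the generators of the second factor are placed in depth $4$.

If two connected graded algebras have Hilbert series $h_1$ and $h_2$, then the Hilbert series $h$ of their free product satisfies $h^{-1}=h_1^{-1}+h_2^{-1}-1$. Here $h_1$ is given by Theorem~\ref{thm:free}, and $h_2^{-1}=1-\mathsf S_K(x)y^4$. Hence $\dim(\gr_F^i\U)_n\le u_{n,i}$, and the lemma follows by summing over $i<r$.
\end{proof}

By parts (i), (iii) and (iv) of Theorem~\ref{thm:motivic}, we have
\begin{equation}\label{eq:lower}
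F^a\U\cdot D_r\HH\subset D_{r-a}\HH.
\end{equation}
Let $\xi\in D_r\HH_n$. Using part (ii), write
\[
\xi=\sum_{0\le m\le n/2}\varphi_m\otimes f_2^m,\qquad\varphi_m\in(\U_{n-2m})^\vee.
\]
For $v\in\U_{n-2m}$, the number $\varphi_m(v)$ is the coefficient of $1\otimes f_2^m$ in $v\xi\in\HH_{2m}$.

If $v\in F^{r+1}\U$, then $v\xi=0$ by \eqref{eq:lower}. So $\varphi_0$ vanishes on $F^{r+1}\U_n$. If $m\ge1$ and $v\in F^r\U_{n-2m}$, then $v\xi\in D_0\HH_{2m}=0$. So $\varphi_m$ vanishes on $F^r\U_{n-2m}$. With Lemma~\ref{lem:filtration} we conclude that
\begin{align*}
\dim D_r\Z_n\le\dim D_r\HH_n
&\le\dim(\U/F^{r+1}\U)_n+\sum_{1\le m\le n/2}\dim(\U/F^r\U)_{n-2m}\\
&\le\sum_{i\le r}u_{n,i}+\sum_{1\le m\le n/2}\ \sum_{i\le r-1}u_{n-2m,i}.
\end{align*}
The right-hand side is the sum over $i\le r$ of the coefficients of $x^ny^i$ in
\[
\frac{1+\mathsf E(x)y}{1-\mathsf O(x)y+\mathsf S_K(x)y^2-\mathsf S_K(x)y^4}.
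\]

Finally, let $K$ be the set of all even weights $k\not\equiv2\bmod12$. Since $\dim S_{12m+2}=m-1$ for $m\ge1$, we have $\mathsf S_K=\mathsf S'$. \qed

\begin{Remark}
Theorem~\ref{thm:free} entered this section only through the Hilbert series of $A_K$. So Conjecture~\ref{conj:free} would give Theorem~\ref{thm:bound} with $\mathsf S$ in place of $\mathsf S'$. This is the upper bound for $\dim D_r\Z_n$ predicted by Conjecture~\ref{conj:BK}.
\end{Remark}

\end{document}
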